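\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem*{cord}{Corollary D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\kk}{\Bbbk}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\ax}{\mathbf{a}}
\newcommand{\bx}{\mathbf{b}}
\newcommand{\ix}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\af}{\mathfrak{a}}
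\newcommand{\sym}{\mathfrak{S}}
\newcommand{\Sh}{\widehat{S}}
\newcommand{\Ih}{\widehat{I}}
\newcommand{\Mh}{\widehat{\mathcal{M}}}
\newcommand{\low}{\text{lower terms}}
\DeclareMathOperator{\des}{des}
\DeclareMathOperator{\sort}{sort}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\area}{area}

\title{A Descent Basis for the Super-Diagonal Coinvariant Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the conjecture of Haglund--Sergel \cite{HS}, which proposes an explicit monomial basis for the coinvariant ring $SDR_n$ of the symmetric group in two commuting and one anticommuting set of variables. The basis contains the Carlsson--Oblomkov basis of the diagonal coinvariants, and it specializes to a Garsia--Stanton basis of the superspace coinvariant ring. We also determine the subquotients of the descent filtration of $SDR_n$: they are complete intersections attached to chordal graphs, whose degrees are the schedule numbers. The spanning argument uses the compatibility of the descent order with shuffles, which Carlsson--Chou and Chou--Hanada used for Garsia--Procesi and $\Delta$-Springer modules. The proof is elementary. It does not use the Hilbert scheme or the shuffle theorem, and it is valid over every field in which $n!\neq 0$.
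\end{abstract}

\section{Introduction}

Fix $n\geq 1$ and a field $\kk$ in which $n!\neq 0$. The \emph{super-diagonal coinvariant ring} is $SDR_n=S/I_n$, where
$$ S:=\kk[x_1,\dots,x_n,y_1,\dots,y_n]\otimes\textstyle\bigwedge[\theta_1,\dots,\theta_n], $$
the group $\sym_n$ permutes the three sets of variables simultaneously, and $I_n$ is generated by the invariants without constant term. Zabrocki \cite{Zab} introduced this ring in characteristic zero. He conjectured that its trigraded Frobenius character is $\sum_{k=0}^{n-1} z^k\Delta'_{e_{n-k-1}}e_n$, the symmetric function in the Delta conjecture of Haglund--Remmel--Wilson \cite{HRW}.

Two quotients of $SDR_n$ are well understood in characteristic zero. The first, obtained by setting the $\theta_i$ to zero, is the \emph{diagonal coinvariant ring} $DR_n$. Haiman \cite{Haiman} used the Hilbert scheme of points in the plane to show that it has dimension $(n+1)^{n-1}$ and character $\nabla e_n$, and the shuffle theorem of Carlsson--Mellit \cite{CM} expresses this character through parking functions.

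The second, obtained by setting one set of commuting variables to zero, is the \emph{superspace coinvariant ring} $SR_n$. Rhoades--Wilson \cite{RW} found its Hilbert series and Murai--Rhoades--Wilson \cite{MRW} found its character. For the whole ring $SDR_n$, Gonz\'alez--Lentfer--Mularczyk \cite{GLM} recently determined the graded multiplicity of the sign representation.

A character formula does not say which monomials form a basis, and this question has its own history. For the classical coinvariant algebra, one answer is the \emph{descent basis} of Garsia and Stanton \cite{Garsia,GS}. It consists of the monomials
$$ g_\sigma(\yy)=\prod_{\sigma_i>\sigma_{i+1}}y_{\sigma_1}\cdots y_{\sigma_i},\qquad \sigma\in\sym_n. $$
Their exponent vectors form the set $\DD_n$ of \emph{descent words}. Carlsson--Oblomkov \cite{CO} obtained a basis of $DR_n$ by multiplying each $g_\sigma(\yy)$ by a box of monomials in $\xx$. Their proof uses affine Springer fibers. For $SR_n$, an analogue of the Artin basis was conjectured by Sagan--Swanson \cite{SS} and established by Angarone--Commins--Karn--Murai--Rhoades \cite{ACKMR}.

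Haglund--Sergel \cite{HS} conjectured a basis for all of $SDR_n$. Let $\ax\in\N^n$ and let $J\subset[n]$ be a set of \emph{marked} indices. The \emph{schedule number} $w_c=w_c(\ax,J)$ of $c\in[n]$ is
\begin{equation}\label{eq: schedule}
\begin{aligned}
w_c&=\#\{d\notin J: a_d=a_c,\ d>c\}+\#\{d\notin J: a_d=a_c-1,\ d<c\}+\delta_{a_c,0} &&(c\notin J),\\
w_c&=\#\{d\notin J: a_d=a_c,\ d<c\}+\#\{d\notin J: a_d=a_c+1,\ d>c\} &&(c\in J),
\end{aligned}
\end{equation}
where $d$ ranges over $[n]$. Write $\theta_J$ for the increasing product of the $\theta_j$ with $j\in J$, and put
$$ \BB_n:=\{\xx^{\ix}\yy^{\ax}\theta_J:\ \ax\in\DD_n,\ J\subset[n],\ 0\leq i_c<w_c(\ax,J)\text{ for all }c\in[n]\}. $$
Our main result is their conjecture.

\begin{thma}
The image of $\BB_n$ is a $\kk$-basis of $SDR_n$.
\end{thma}

To our knowledge, for general $n$ this was known only in $\theta$-degree zero, where it is the theorem of Carlsson--Oblomkov. We do not assume that case, nor Haiman's theorem.

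The proof also explains the schedule numbers. We order the monomials $\yy^\ax\theta_J$ by a refinement of the descent order on $\ax$, and filter $SDR_n$ by the $\kk[\xx]$-submodules generated by initial segments. To each pair $(\ax,J)$ we attach a chordal graph $G^+(\ax,J)$, and to each graph $G$ an explicit ideal $\af(G)\subset\kk[\xx]$.

\begin{thmb}
The subquotient of $SDR_n$ indexed by $\yy^\ax\theta_J$ is isomorphic to $\kk[\xx]/\af(G^+(\ax,J))$. It vanishes if some $w_c$ is zero. Otherwise it is an Artinian complete intersection with relations of degrees $w_1,\dots,w_n$.
\end{thmb}

Our spanning argument uses the descent order, following the work of Chou--Hanada \cite{CH} on $\Delta$-Springer modules, which builds on that of Carlsson--Chou \cite{CC} on Garsia--Procesi modules. Their bases consist of shuffles of descent words and, in \cite{CH}, of additional single letters. The descent order is compatible with shuffling, so leading terms can be controlled one subword at a time, and a count finishes the proof. We apply this principle to relations. If deleting some letters from $\ax$ leaves a word with a gap, then that shorter word can be straightened. We shuffle the deleted letters back in, at the cost of one linear factor in $\xx$ or $\theta$ for each of them. The part of the resulting basis with no $x$-variables is again a set of shuffles.

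\begin{corc}
The ring $SR_n$, in the variables $y_i$ and $\theta_i$, has a basis consisting of the monomials $\yy^\ax\theta_J$ such that the unmarked letters of $\ax$ form a descent word and the leftmost largest letter of $\ax$ is unmarked.
\end{corc}

In \cite{CC,CH} the dimension of the module is known beforehand. Here we have to bound it from below, which we do by lifting Koszul syzygies with explicit polynomials. The Hilbert series is therefore a consequence of the basis. Let $q,t,z$ record the degrees in $\xx,\yy,\theta$.

\begin{cord}
We have
$$ \Hilb(SDR_n;q,t,z)=\sum_{\ax\in\DD_n}\sum_{J\subset[n]}t^{|\ax|}z^{|J|}\prod_{c=1}^n[w_c(\ax,J)]_q . $$
\end{cord}

\textbf{Section} \ref{sec:bg} collects the facts we need on power sums, the descent order and leading coefficients. \textbf{Section} \ref{sec:graph} constructs monomial bases of the rings $\kk[\xx]/\af(G)$. \textbf{Section} \ref{sec:counting} attaches two graphs to a marked word and counts $\BB_n$. \textbf{Section} \ref{sec:des} proves Theorems A and B. \textbf{Section} \ref{sec:hilb} derives the corollaries and compares them with earlier formulas and bases.

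\section{Background}\label{sec:bg}

\subsection{Notation and Power Sums}

We write $\N=\{0,1,2,\dots\}$, $[n]=\{1,\dots,n\}$, $|\ax|=a_1+\dots+a_n$ and $[m]_q=1+q+\dots+q^{m-1}$. For a set $K$ of indices, $\one_K$ is its indicator vector and $y_K=\prod_{k\in K}y_k$.

Put $\zz_k=(x_k,y_k,\theta_k)$. We also use two auxiliary triples $\zz=(x,y,\theta)$ and $\zz'=(x',y',\theta')$, in which $\theta$ and $\theta'$ are further anticommuting variables. Substituting one triple for another is an algebra homomorphism.

\begin{lem}\label{lem: power sums}
The ideal $I_n$ is generated by the power sums $\sum_{k=1}^n m(\zz_k)$, where $m$ is a nonconstant monomial in $x,y,\theta$. In particular,
$$\sum_{k=1}^n\big(F(\zz_k)-F(0,0,0)\big)\in I_n\qquad\text{for every }F\in S[\zz].$$
\end{lem}

\begin{proof}
This is the usual argument for Weyl's theorem. As $n!$ is invertible, the invariants without constant term are spanned by the sums $\sum m_1(\zz_{k_1})\cdots m_r(\zz_{k_r})$ over distinct $k_1,\dots,k_r$, where $r\geq1$ and the $m_i$ are nonconstant monomials. Such a sum differs from a product of $r$ power sums by a combination of sums of the same kind with smaller $r$. Induct on $r$.
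\end{proof}

\subsection{Descent Words and the Descent Order}

The exponent of $y_c$ in $g_\sigma$ is the number of increasing runs of $\sigma$ after the run containing $c$. Hence $\ax\in\N^n$ is a descent word if and only if
\begin{equation}\label{eq: descent word}
\text{for each letter $i>0$ of $\ax$, some $i-1$ occurs to the left of the rightmost $i$.}
\end{equation}

Let $\sort(\ax)$ be the weakly decreasing rearrangement of $\ax$. The \emph{descent order} $\leq_{\des}$ on $\N^n$ compares $\sort(\ax)$ and $\sort(\bx)$ lexicographically, and breaks ties by comparing $\ax$ and $\bx$ lexicographically. Each word has finitely many predecessors. The compatibility with shuffles is the following statement.

\begin{lem}[\cite{CC}, {\cite[Lemma 2.6]{CH}}]\label{lem: shuffle}
Let $[n]=A\sqcup A'$. If $\ax|_A\leq_{\des}\bx|_A$ and $\ax|_{A'}\leq_{\des}\bx|_{A'}$, then $\ax\leq_{\des}\bx$.
\end{lem}

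We use it to carry out the classical straightening step (see \cite{Allen}) inside a subword.

\begin{lem}\label{lem: straighten}
Let $\bx\in\N^n$ and let $T,L\subset[n]$ be disjoint. Assume that for all $t\in T$ and $d\in L$, either $b_t>b_d$, or $b_t=b_d$ and $t<d$. Then $\bx+\one_K<_{\des}\bx+\one_T$ for every $K\subset T\cup L$ with $|K|=|T|$ and $K\neq T$.
\end{lem}

\begin{proof}
Choose $d\in K\setminus T$ and $t\in T\setminus K$, and replace $d$ by $t$ in $K$. Consider the subword of $\bx+\one_K$ on $\{t,d\}$. If $b_t>b_d$, its largest letter increases. If $b_t=b_d$, its two letters are exchanged and it increases lexicographically. By Lemma \ref{lem: shuffle} the whole word increases. Repeat until $K=T$.
\end{proof}

\subsection{Leading Coefficients}\label{subsec: lc}

Let $F$ be a free $\kk[\xx]$-module with a totally ordered basis in which each element has finitely many predecessors, and let $I\subset F$ be a submodule. For a basis element $m$, an expression $fm+\low$ means $fm$ plus a $\kk[\xx]$-combination of smaller basis elements. We allow $f=0$. Define the ideal
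$$ \lc_m(I):=\{f\in\kk[\xx]:\ I\text{ contains an element } fm+\low\}. $$
The initial segments of the basis generate a filtration of $F/I$ whose subquotients are the rings $\kk[\xx]/\lc_m(I)$. In particular,
\begin{equation}\label{eq: dim lc}
\dim F/I=\sum_m\dim\kk[\xx]/\lc_m(I),
\end{equation}
and spanning sets of these rings, multiplied by the corresponding $m$, together span $F/I$.

\section{Graph Construction for the $x$-Variables}\label{sec:graph}

In this section $G$ is a simple graph whose vertex set $V$ satisfies $0\in V\subset\{0,1,\dots,n\}$. We let $\kk[\xx]$ be the polynomial ring in the $x_c$ with $c\in V\setminus\{0\}$, and we set $x_0=0$ for the rest of the paper. For any vector $u=(u(k))_{k\in V}$ put
$$ \partial u:=\sum_{k\in V\setminus\{0\}}\big(u(k)-u(0)\big). $$

\begin{defn}
Let $\MM(G)$ be the module of all $u\in\kk[\xx]^V$ such that $x_c-x_d$ divides $u(c)-u(d)$ for every edge $\{c,d\}$. Define $\af(G):=\partial\MM(G)$ and $R(G):=\kk[\xx]/\af(G)$.
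\end{defn}

The vectors with $u(0)=0$ are the logarithmic derivations of the graphic arrangement of $G$. Thus $R(G)$ is a Solomon--Terao algebra in the sense of Abe--Maeno--Murai--Numata \cite{AMMN}, taken with respect to the linear form $\sum x_c$.

Given a total order on $V$, let $E(c)$ be the set of neighbors of $c$ that precede $c$. The order is an \emph{elimination order} if every $E(c)$ is a clique, and it is \emph{rooted} if $0$ comes first. The graphs that have an elimination order are the chordal graphs. A family $(\psi_c)_{c\in V}$ in $\MM(G)$ is \emph{triangular} if $\psi_c$ is homogeneous of degree $|E(c)|$ and
$$ \psi_c(k)=0\ \text{ for $k$ preceding $c$},\qquad \psi_c(c)=\prod_{j\in E(c)}(x_c-x_j). $$
The next lemma is a form of the well-known freeness of chordal graphic arrangements; compare \cite{ST}.

\begin{lem}\label{lem: triangular}
A triangular family is a basis of $\MM(G)$. Every elimination order has a triangular family.
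\end{lem}

\begin{proof}
If $u(c)$ is the first nonzero entry of $u\in\MM(G)$, then it is divisible by the pairwise nonproportional forms $x_c-x_j$ with $j\in E(c)$. Subtracting a multiple of $\psi_c$ removes this entry. So the family spans, and it is independent by triangularity.

Given an elimination order, let $K$ be the component of $c$ in the graph obtained by deleting the vertices $E(c)$. Put $\psi_c(k)=\prod_{j\in E(c)}(x_k-x_j)$ for $k\in K$, and $\psi_c(k)=0$ otherwise. Every edge leaving $K$ ends in $E(c)$, so $\psi_c\in\MM(G)$. Suppose that a vertex of $K$ precedes $c$, and take a shortest path in $K$ from $c$ to such a vertex. The path has interior vertices because $K\cap E(c)=\varnothing$, and they all come after $c$. The latest of them is preceded by both of its neighbors on the path. Those neighbors are therefore adjacent, which shortens the path. This contradiction shows that the family is triangular.
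\end{proof}

For a rooted order we may take $\psi_0=(1,\dots,1)$. Then $\af(G)$ is generated by the $\partial\psi_c$ with $c\neq0$, and these $\psi_c$ are a basis of the submodule where $u(0)=0$.

The following proof is by deletion and contraction. Arguments of this type were used for Hessenberg varieties in \cite{HHMPT} and for $SR_n$ in \cite{ACKMR}.

\begin{prop}\label{prop: graph basis}
Fix a rooted elimination order of $G$ and a triangular family.
\begin{enumerate}[(a)]
\item The monomials $\prod_{c\neq0}x_c^{i_c}$ with $0\leq i_c<|E(c)|$ form a basis of $R(G)$. If $R(G)\neq0$, then the $\partial\psi_c$ with $c\neq 0$ form a regular sequence.
\item Every $u\in\MM(G)$ with $u(0)=0$ and $\partial u=0$ is a $\kk[\xx]$-combination of the vectors $(\partial\psi_c)\psi_d-(\partial\psi_d)\psi_c$ with $c,d\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $E(c)=\varnothing$ for some $c\neq0$. The vector constructed in Lemma \ref{lem: triangular} is then sent by $\partial$ to $|K|$, which is a unit since $1\leq|K|\leq n$. So $R(G)=0$, which is (a). The Koszul complex of a sequence generating the unit ideal is exact, which gives (b).

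Next we show that the monomials always span, by induction on the number of edges. If $0$ has no neighbor, then either $V=\{0\}$ or the previous paragraph applies to the second vertex. Otherwise let $s$ be the last neighbor of $0$. Let $G'$ be obtained by deleting the edge $\{0,s\}$, and let $G''$ be obtained by merging $s$ into $0$. Give both the induced order.

No set $E(c)$ contains both $0$ and $s$, by the choice of $s$. So the order on $G'$ is an elimination order, and the only change is that $E(s)$ loses the vertex $0$. If $u\in\MM(G')$, then $x_su\in\MM(G)$. Hence multiplication by $x_s$ maps $R(G')$ onto $x_sR(G)$. By induction, $x_sR(G)$ is spanned by the listed monomials with $i_s\geq1$.

Every nonzero vertex of $E(s)$ is already adjacent to $0$. So in $G''$ the set $E(c)$ is unchanged for $c$ before $s$. For $c$ after $s$ we have $0\notin E(c)$, and $s$ is replaced by $0$ if it occurs. Thus $G''$ has an elimination order with the same numbers $|E(c)|$ for $c\neq s$. For $c\neq0,s$, the entry $\psi_c(s)$ is divisible by $x_s$. Setting $x_s=0$ in these $\psi_c$, dropping that entry, and adding the vector $(1,\dots,1)$ therefore gives a triangular family for $G''$. Hence $R(G)/x_sR(G)$ is a quotient of $R(G'')$. By induction it is spanned by the listed monomials with $i_s=0$.

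So $R(G)$ is finite dimensional. If all $E(c)$ with $c\neq0$ are nonempty, then $\af(G)$ is generated by $|V|-1$ forms of positive degrees $|E(c)|$ in $|V|-1$ variables. They must form a regular sequence. This gives $\dim R(G)=\prod_{c\neq0}|E(c)|$, proving (a), and exactness of the Koszul complex, proving (b).
\end{proof}

\section{Combinatorial Constructions}\label{sec:counting}

From now on $V=\{0,1,\dots,n\}$ and $N=n+1$. We encode a word by points on a line.

\begin{defn}
The \emph{heights} of $\ax\in\N^n$ are
$$ p_0=0,\qquad p_c=p_c(\ax)=N(a_c+1)-c\quad(c\in[n]). $$
Write $H(\ax)=\{p_c:c\in V\}$. We say that $c$ is \emph{just below} $d$, and that $d$ is \emph{just above} $c$, if $0<p_d-p_c<N$.
\end{defn}

The heights are pairwise incongruent modulo $N$, and the residue of $p_c$ determines $c$. For $c,d\in[n]$, the index $d$ is just below $c$ exactly when
\begin{equation}\label{eq: just below}
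a_d=a_c\text{ and }d>c,\qquad\text{or}\qquad a_d=a_c-1\text{ and }d<c.
\end{equation}
The index $0$ is just below $c$ exactly when $a_c=0$. By \eqref{eq: descent word}, the word $\ax$ lies in $\DD_n$ if and only if every $c\in[n]$ has an index just below it. Equivalently, consecutive elements of $H(\ax)$ differ by less than $N$.

\begin{defn}
Let $\ax\in\N^n$ and $J\subset V$. We define two graphs on $V$. Their edges are pairs $\{c,d\}$ with $c$ just below $d$. Such a pair is an edge of $G^+(\ax,J)$ if $d\notin J$, and it is an edge of $G^-(\ax,J)$ if $c\notin J$.
\end{defn}

\begin{lem}\label{lem: orders}
\begin{enumerate}[(a)]
\item Increasing height is a rooted elimination order of $G^-(\ax,J)$, and $E(c)$ consists of the unmarked indices just below $c$.
\item Decreasing height is an elimination order of $G^+(\ax,J)$, and $E(c)$ consists of the unmarked indices just above $c$.
\item Let $J\subset[n]$. List the unmarked indices by increasing height, followed by the marked ones. This is a rooted elimination order of $G^+(\ax,J)$, and $|E(c)|=w_c(\ax,J)$ for $c\in[n]$.
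\end{enumerate}
\end{lem}

\begin{proof}
Unmarked indices whose heights differ by less than $N$ are adjacent in both graphs. So the unmarked indices just below $c$ form a clique, as do those just above $c$. This proves (a) and (b). In (c), the set $E(c)$ is the first of these cliques if $c\notin J$ and the second if $c\in J$. Now compare \eqref{eq: just below} with \eqref{eq: schedule}.
\end{proof}

If $\ax\notin\DD_n$, then $G^+(\ax,J)$ is disconnected, so some $w_c$ is zero by (c). We may therefore let $\ax$ range over all of $\N^n$ in the definition of $\BB_n$.

\begin{example}\label{ex: n=3}
For $n=3$, the table lists the pairs $(\ax,J)$ with positive schedule $w_1w_2w_3$. They give $|\BB_3|=28$.
\begin{center}
\begin{tabular}{c|c|l|c}
$\ax$ & $(p_1,p_2,p_3)$ & $J$ and schedule & monomials\\ \hline
$000$ & $(3,2,1)$ & $\varnothing:321,\quad\{2\}:211,\quad\{3\}:212,\quad\{2,3\}:111$ & $13$\\
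$001$ & $(3,2,5)$ & $\varnothing:212,\quad\{1\}:111,\quad\{2\}:121$ & $7$\\
$010$ & $(3,6,1)$ & $\varnothing:211,\quad\{3\}:111$ & $3$\\
$011$ & $(3,6,5)$ & $\varnothing:121,\quad\{3\}:111$ & $3$\\
$101$ & $(7,2,5)$ & $\varnothing:111$ & $1$\\
$012$ & $(3,6,9)$ & $\varnothing:111$ & $1$
\end{tabular}
\end{center}
\end{example}

The graphs $G^+$ will give an upper bound for $\dim SDR_n$, and the graphs $G^-$ a lower bound. The two bounds agree by a reflection.

\begin{prop}\label{prop: count}
We have
$$ 2\,|\BB_n|=\sum_{\ax\in\DD_n}\sum_{J\subset V}\dim R(G^-(\ax,J)). $$
\end{prop}

\begin{proof}
For a graph with an elimination order, let $\pi(G)$ be the product of the $|E(c)|$ over all vertices but the first. The chromatic polynomial of $G$ is $\prod_c(\tau-|E(c)|)$, so $\pi(G)$ depends only on the isomorphism class of $G$. By Lemma \ref{lem: orders}(c), $|\BB_n|$ is the sum of $\pi(G^+(\ax,J))$ over $\ax\in\DD_n$ and $J\subset[n]$. Marking $0$ does not change $G^+$, so the sum over all $J\subset V$ is $2|\BB_n|$.

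The map $\ax\mapsto H(\ax)$ identifies $\DD_n$ with the sets of $N$ integers that have minimum $0$, are pairwise incongruent modulo $N$, and have consecutive differences less than $N$. The reflection $H\mapsto\max(H)-H$ is an involution on these sets. Carrying the marks along, we obtain an involution $(\ax,J)\mapsto(\ax^*,J^*)$ with $G^+(\ax,J)\cong G^-(\ax^*,J^*)$. Finally, $\pi(G^-(\ax,J))=\dim R(G^-(\ax,J))$ by Lemma \ref{lem: orders}(a) and Proposition \ref{prop: graph basis}.
\end{proof}

\section{Descent Basis}\label{sec:des}

We first show that $\BB_n$ spans $SDR_n$, by exhibiting enough relations. We then show that $\dim SDR_n\geq|\BB_n|$. For this we describe the possible leading coefficients of a relation, and prove that cancellation of leading terms produces no others.

Both halves use the following polynomials. Given the marked set $J$ and a subset $W\subset V$, put
$$ g_W(x):=\prod_{j\in W\setminus J}(x-x_j),\qquad \phi_W(\zz):=g_W(x)\prod_{j\in W\cap J}(\theta_j-\theta). $$
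Products of anticommuting factors are taken in increasing order of the index. Note that $\phi_W(\zz_j)=0$ for every $j\in W$.

\subsection{Straightening Relations}

In this subsection $J\subset[n]$ and $\zz_0=(0,0,0)$. Order the $\kk[\xx]$-basis $\{\yy^\ax\theta_J\}$ of $S$ first by the descent order on $\ax$, then by $\sum_{j\in J}p_j(\ax)$, breaking the remaining ties arbitrarily. This is the order in Theorem B.

\begin{prop}\label{prop: relations}
For all $\ax\in\N^n$ and $J\subset[n]$, we have $\af(G^+(\ax,J))\subset\lc_{\yy^\ax\theta_J}(I_n)$.
\end{prop}

\begin{proof}
For $c\in V$, split $V$ into
$$ L=\{k:p_k\leq p_c\},\qquad W=\{k:p_c<p_k<p_c+N\},\qquad T=\{k:p_k>p_c+N\}. $$
Define $\chi_c(k)=g_W(x_k)$ for $k\in L$, and $\chi_c(k)=0$ otherwise. Every edge of $G^+(\ax,J)$ that leaves $L$ ends in $W\setminus J$. So the $\chi_c$ lie in $\MM(G^+(\ax,J))$, and they are triangular for the order of Lemma \ref{lem: orders}(b). By Lemma \ref{lem: triangular}, it is enough to show that $\partial\chi_c\in\lc_{\yy^\ax\theta_J}(I_n)$.

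The heights in $T$ exceed $N$, so $\bx=\ax-\one_T$ lies in $\N^n$. Write $e_i(A)$ for the elementary symmetric polynomial in the $y_k$ with $k\in A$, and set
$$ F(\zz):=\yy^{\bx}\,\theta_{J\setminus W}\,\phi_W(\zz)\sum_{i=0}^{|T|}(-y)^i\,e_{|T|-i}(L\cup T). $$
Then $F(\zz_k)=0$ for $k\in W$. For $k\in L\cup T$, the sum evaluates to $e_{|T|}((L\cup T)\setminus\{k\})$, so
$$ F(\zz_k)=\theta_{J\setminus W}\,\phi_W(\zz_k)\sum_K\yy^{\bx+\one_K}, $$
where $K$ runs over the subsets of $(L\cup T)\setminus\{0,k\}$ of size $|T|$.

For $t\in T$ and $d\in L\setminus\{0\}$ we have $p_t(\bx)>p_c(\ax)\geq p_d(\bx)$. This is the hypothesis of Lemma \ref{lem: straighten}, so all terms with $K\neq T$ are lower than $\yy^\ax\theta_J$. The term $K=T$ occurs exactly when $k\in L$. In that case $\theta_{J\setminus W}\phi_W(\zz_k)$ equals $\pm g_W(x_k)\theta_J$ plus terms in which some $\theta_j$ with $j\in W$ is replaced by $\theta_k$. These are lower because $p_k<p_j$. Thus, with a sign independent of $k$,
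$$ F(\zz_k)=\pm\chi_c(k)\,\yy^\ax\theta_J+\low\qquad(k\in V). $$
Apply $\partial$. The result lies in $I_n$ by Lemma \ref{lem: power sums}.
\end{proof}

\begin{example}
Take $\ax=010$, $J=\varnothing$ and $c=3$. Then $L=\{0,3\}$, $W=\{1\}$ and $T=\{2\}$. Deleting the first letter leaves $10$, which is not a descent word. We have $F=(x-x_1)(y_2+y_3-y)$, and the relation is $(2x_1+x_3)y_2+(2x_1+x_2)y_3\in I_3$.
\end{example}

\begin{cor}\label{cor: span}
The set $\BB_n$ spans $SDR_n$.
\end{cor}

\begin{proof}
By Proposition \ref{prop: graph basis} and Lemma \ref{lem: orders}(c), the monomials $\xx^\ix$ with $i_c<w_c$ span $R(G^+(\ax,J))$. By Proposition \ref{prop: relations} they span $\kk[\xx]/\lc_{\yy^\ax\theta_J}(I_n)$. Now use Section \ref{subsec: lc}.
\end{proof}

\subsection{Leading Coefficients of Evaluation Vectors}

For the lower bound we allow the index $0$ to be marked. Adjoin an anticommuting variable $\theta_0$ to $S$ to obtain a ring $\Sh$, and from now on put $\zz_0=(x_0,y_0,\theta_0)=(0,0,\theta_0)$. Define
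$$ \Mh:=\{(F(\zz_k))_{k\in V}:\ F\in\Sh[\zz]\},\qquad \Ih:=\partial\Mh. $$
The ideal $\Ih$ is generated by $\theta_1+\dots+\theta_n-n\theta_0$ together with the power sums $\sum_{k=1}^n m(\zz_k)$ for $m\neq1,\theta$. By Lemma \ref{lem: power sums}, the automorphism $\theta_k\mapsto\theta_k+\theta_0$ $(k\in[n])$ carries $\Ih$ onto $I_n\Sh$. Hence
\begin{equation}\label{eq: double}
\dim\Sh/\Ih=2\dim SDR_n.
\end{equation}

We use a second order on words. Write $\bx\prec\ax$ if $|\bx|<|\ax|$, or if $|\bx|=|\ax|$ and the least element of the symmetric difference of $H(\ax)$ and $H(\bx)$ lies in $H(\ax)$. Order the $\kk[\xx]$-basis $\{\yy^\ax\theta_J:J\subset V\}$ of $\Sh$ first by $\prec$. For fixed $\ax$, declare a monomial to be \emph{lower} when $\sum_{j\in J}p_j$ is \emph{larger}, and break ties arbitrarily. This order is in force through Proposition \ref{prop: lower bound}.

The \emph{leading monomial} of a nonzero vector $v\in\Sh^V$ is the largest basis element that occurs in any entry. Its coefficients in the entries of $v$ form the \emph{leading vector} $u\in\kk[\xx]^V$.

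\begin{lem}\label{lem: leading vector}
If $v\in\Mh$ has leading monomial $\yy^\ax\theta_J$, then its leading vector $u$ lies in $\MM(G^-(\ax,J))$.
\end{lem}

\begin{proof}
Let $c\notin J$ be just below $d$, and let $\rho$ be the substitution $\zz_d\mapsto\zz_c$. Then $\rho(v(c)-v(d))=0$. The element $\rho(\yy^\ax\theta_J)$ is nonzero, because $c\notin J$ and because $a_d=0$ when $c=0$. We claim that every other monomial $\yy^\bx\theta_K$ with $\rho(\yy^\bx\theta_K)=\pm\rho(\yy^\ax\theta_J)$ is higher than $\yy^\ax\theta_J$.

Suppose $\bx\neq\ax$. Then $c\neq0$, the two words agree outside $\{c,d\}$, and $b_c+b_d=a_c+a_d$. So one of the heights $p_c,p_d$ drops by at least $N$ in passing from $\ax$ to $\bx$. Since $p_d(\ax)-N<p_c(\ax)$, it lands below both $p_c(\ax)$ and $p_d(\ax)$. Thus $\bx\succ\ax$. If instead $\bx=\ax$, then $d\in J$ and $K=(J\setminus\{d\})\cup\{c\}$, which has a smaller sum of heights. This proves the claim.

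None of these other monomials occurs in $v$. Therefore $\rho(u(c)-u(d))=0$.
\end{proof}

Fix $\ax\in\N^n$ and $J\subset V$. For $c\in[n]$, split $V$ into
$$ L_c=\{k:p_k<p_c-N\},\qquad W_c=\{k:p_c-N<p_k<p_c\},\qquad T_c=\{k:p_k\geq p_c\}. $$
The set $L_c$ is nonempty exactly when $p_c>N$, and then $y_{T_c}$ divides $\yy^\ax$. Define
\begin{equation}\label{eq: psi}
\psi_c(k):=\begin{cases}g_{W_c}(x_k)&\text{if }k\in T_c,\\0&\text{otherwise.}\end{cases}
\end{equation}
Every edge of $G^-(\ax,J)$ that leaves $T_c$ ends in $W_c\setminus J$. So these vectors, with $\psi_0=(1,\dots,1)$, form a triangular family for the order of Lemma \ref{lem: orders}(a).

We will recognize lower terms by the following test.

\begin{lem}\label{lem: test}
Let $c\in[n]$ and $\bx\in\N^n$ with $|\bx|=|\ax|$. Suppose that $b_k\geq a_k$ for all $k\in L_c\setminus\{0\}$, with at least one strict inequality, and that $p_k(\bx)\geq p_c(\ax)-N$ for all $k\notin L_c$. Then $\bx\prec\ax$.
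\end{lem}

\begin{proof}
Among the $k\in L_c\setminus\{0\}$ with $b_k>a_k$, take the one with $p_k(\ax)$ least. Then $p_k(\ax)\notin H(\bx)$, and every element of $H(\bx)\setminus H(\ax)$ is larger than $p_k(\ax)$.
\end{proof}

\subsection{Lifting the Koszul Syzygies}

We keep $(\ax,J)$ fixed. The next proposition is the main step of the lower bound.

\begin{prop}\label{prop: lift}
Let $c,d\in[n]$ with $p_c<p_d$. There is a polynomial $\Phi\in\Sh[\zz,\zz']$ with $\Phi(\zz',\zz)=-\Phi(\zz,\zz')$ such that, for all $k,l\in V$,
\begin{equation}\label{eq: lift}
\Phi(\zz_k,\zz_l)=\big(\psi_d(k)\psi_c(l)-\psi_d(l)\psi_c(k)\big)\,\yy^\ax\theta_J+\low.
\end{equation}
\end{prop}

Here $n\geq2$, so $2$ is invertible and antisymmetry settles the case $k=l$. It is also enough to obtain \eqref{eq: lift} up to a sign independent of $k$ and $l$. The construction depends on whether $c$ is just below $d$.

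\begin{proof}[Proof when $p_d-p_c>N$]
For $e\in\{c,d\}$ put
$$ Y_e(y):=1-\prod_{t\in T_e}(1-y/y_t)\quad\text{if }L_e\neq\varnothing,\qqu Y_e:=1\quad\text{if }L_e=\varnothing. $$
Then $Y_e(y_k)=1$ for $k\in T_e$. If $L_e\neq\varnothing$, every term of $Y_e$ has the form $\pm y^{|K|}/y_K$ with $\varnothing\neq K\subset T_e$. Set
$$ F(\zz,\zz'):=\yy^\ax\,\theta_{J\setminus(W_c\cup W_d)}\;\phi_{W_d}(\zz)\,Y_d(y)\;\phi_{W_c}(\zz')\,Y_c(y'). $$
This is a polynomial. Indeed, if $L_c\neq\varnothing$ then $p_d>2N$, so $a_t\geq2$ for $t\in T_d$. We evaluate $F(\zz_k,\zz_l)$ in four cases.
\begin{itemize}
\item If $k\in W_d$ or $l\in W_c$, it is zero.
\item If $l\in L_c$, every term contains an extra factor $y_l$; in particular it is zero if $l=0$. Relative to $\ax$, exponents drop by at most one on $T_c\setminus T_d$, by at most two on $T_d$, and nowhere else. Since $p_d-2N>p_c-N$, all terms are lower by Lemma \ref{lem: test}.
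\item If $l\in T_c$ and $k\in L_d$, then $Y_c(y_l)=1$, and all terms are lower by Lemma \ref{lem: test} applied to $d$.
\item If $l\in T_c$ and $k\in T_d$, both factors $Y_c,Y_d$ equal $1$. As $W_c$ and $W_d$ are disjoint, we obtain $\pm\psi_d(k)\psi_c(l)\,\yy^\ax\theta_J$ plus terms in which marked indices are replaced by indices of greater height. These are lower.
\end{itemize}
So $\Phi=\pm(F(\zz,\zz')-F(\zz',\zz))$ satisfies \eqref{eq: lift}.
\end{proof}

Now assume $p_d-p_c<N$. The product above may no longer be a polynomial, and $W_c$ and $W_d$ may share marked indices. Put
$$ M:=W_c\setminus W_d,\qquad C:=W_c\cap W_d,\qquad U:=W_d\setminus W_c,\qquad X:=T_d\cup(M\setminus J). $$
In order of increasing height,
$$ V=L_c\sqcup M\sqcup C\sqcup U\sqcup T_d,\qquad\text{with}\quad L_d=L_c\cup M,\quad T_c=U\cup T_d. $$
We deal with the commuting variables first.

\begin{lem}\label{lem: B}
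There is a polynomial $B(\zz,\zz')$ in $x,y,x',y'$, with coefficients in $\kk[\xx,y_1^{\pm1},\dots,y_n^{\pm1}]$, which is homogeneous of total degree zero in $y,y',y_1,\dots,y_n$ and has the following properties.
\begin{enumerate}[(i)]
\item The product $\yy^\ax B$ has no denominators. If $L_c\neq\varnothing$, then $y_{T_c}B$ has no denominators and is divisible by $yy'$.
\item After setting $x'=x$, the polynomial $B$ is symmetric in $y$ and $y'$.
\item For $k\in X$ and $l\in(X\setminus\{k\})\cup U$,
$$ B(\zz_k,\zz_l)=\sum_{\substack{k\in K\subset X\\|K|=|T_d|}}\frac{y_K}{y_{T_d}}\prod_{j\in X\setminus K}(x_l-x_j). $$
\end{enumerate}
\end{lem}

\begin{proof}
If $L_d=\varnothing$, then $X=T_d$ and $L_c=\varnothing$, so $B=1$ works. Otherwise $y_{T_d}$ divides $\yy^\ax$. Let $m=|T_d|$, let $\zeta$ be a new variable, and define
$$ r(s):=\prod_{j\in X}(s-x_j+\zeta y_j),\qquad r[s,s']:=\frac{r(s)-r(s')}{s-s'}. $$
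Writing $[\zeta^i]$ for coefficient extraction, put
$$ f(x,y):=\frac{1}{y_{T_d}}[\zeta^m]\,r(x-\zeta y),\qquad
Q(x,y;x',y'):=\frac{y}{y_{T_d}}[\zeta^{m-1}]\,r[x-\zeta y,\,x'-\zeta y']. $$
Let $A(y):=\prod_{j\in U}(1-y/y_j)$ if $L_c\neq\varnothing$, and $A:=0$ if $L_c=\varnothing$. We take
\begin{equation}\label{eq: B}
B:=Q(x,y;x',0)-A(y')\,Q(x,y;x',y')+\left(1-\frac{yA(y')-y'A(y)}{y-y'}\right)f(x,y).
\end{equation}
This is a polynomial in $x,y,x',y'$ with the stated homogeneity.

Its denominator divides $y_{T_d}$ if $L_c=\varnothing$, and divides $y_Uy_{T_d}=y_{T_c}$ otherwise. In the second case $A(0)=1$, so the coefficient of $f$ in \eqref{eq: B} vanishes at $y=0$ and at $y'=0$. The first two terms are divisible by $y$, and they cancel at $y'=0$. This proves (i).

When $x'=x$, the arguments of $r[\,\cdot\,,\cdot\,]$ differ by $\zeta(y'-y)$. Hence
$$ Q(x,y;x,y')=-y\,\frac{f(x,y)-f(x,y')}{y-y'}. $$
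Substituting this into \eqref{eq: B} gives
$$ B\big|_{x'=x}=f(x,0)-\frac{yA(y')f(x,y')-y'A(y)f(x,y)}{y-y'}, $$
which proves (ii).

Finally, for $k\in X$ we have $r(x_k-\zeta y_k)=0$. So $f(x_k,y_k)=0$ and
$$ Q(x_k,y_k;x',y')=\frac{y_k}{y_{T_d}}[\zeta^{m-1}]\prod_{j\in X\setminus\{k\}}\big(x'-x_j+\zeta(y_j-y')\big). $$
This vanishes at $\zz'=\zz_l$ for $l\in X\setminus\{k\}$, while $A(y_l)=0$ for $l\in U$. In both cases $B(\zz_k,\zz_l)=Q(x_k,y_k;x_l,0)$, and expanding the product gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: lift} when $p_d-p_c<N$]
We handle the marked indices of $W_c$ by linear interpolation. Put $\eta:=(\theta-\theta')/(x-x')$ and
$$ \Gamma(\zz,\zz'):=g_C(x)\,g_C(x')\prod_{j\in W_c\cap J}\big(\theta_j-\theta-(x_j-x)\eta\big). $$
Since $\theta+(x_j-x)\eta=\theta'+(x_j-x')\eta$, the element $\Gamma$ is symmetric in $\zz$ and $\zz'$. Since $\eta^2=0$, it has the form $\Gamma_0+\Gamma_1\eta$ with $\Gamma_0,\Gamma_1$ polynomials. Next put
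$$ \Lambda(\zz,\zz'):=\phi_U(\zz)\,B(\zz,\zz')-\phi_U(\zz')\,B(\zz',\zz). $$
By Lemma \ref{lem: B}(i) and (ii), $\yy^\ax\Lambda$ is a polynomial that vanishes when $x=x'$ and $\theta=\theta'$. So it lies in the ideal $(x-x',\theta-\theta')$, and its product with $\eta$ is a polynomial. Therefore
$$ \Phi:=\yy^\ax\,\theta_{J\setminus(W_c\cup U)}\,\Gamma\,\Lambda $$
is an antisymmetric element of $\Sh[\zz,\zz']$.

For $k\neq l$ we may evaluate the factors of $\Phi$ separately, with coefficients in $\kk(\xx)$. Note that $\Gamma$ and $\phi_U$ involve no $y$-variables. Recall that $V$ is the disjoint union of $C\cup(M\cap J)$, $L_c$ and $X\cup U$.

If $k$ or $l$ lies in $C\cup(M\cap J)$, then $\Gamma(\zz_k,\zz_l)=0$. If $k$ or $l$ lies in $L_c$, then all terms of $\Phi(\zz_k,\zz_l)$ are lower, by Lemma \ref{lem: B}(i) and Lemma \ref{lem: test}. Both $\psi_c$ and $\psi_d$ vanish at such indices, so \eqref{eq: lift} holds in these cases.

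Now let $k,l\in X\cup U$, and consider the first half of $\Phi(\zz_k,\zz_l)$, namely
\begin{equation}\label{eq: half}
\yy^\ax\,\theta_{J\setminus(W_c\cup U)}\,\Gamma(\zz_k,\zz_l)\,\phi_U(\zz_k)\,B(\zz_k,\zz_l).
\end{equation}
It is zero if $k\in U$. If $k\in X$, expand $B$ by Lemma \ref{lem: B}(iii). A nonzero term with $K\neq T_d$ raises some exponent in $M\subset L_d$, and lowers only exponents in $T_d$, each by at most one. It is lower by Lemma \ref{lem: test} applied to $d$. The term $K=T_d$ occurs only for $k\in T_d$. It equals $g_M(x_l)$, which vanishes unless $l\in T_c$.

So let $k\in T_d$ and $l\in T_c$. Choosing $\theta_j$ from every anticommuting factor of $\Gamma$ and $\phi_U$ gives
$$ \pm\,g_C(x_k)g_U(x_k)\,g_C(x_l)g_M(x_l)\,\yy^\ax\theta_J=\pm\,\psi_d(k)\psi_c(l)\,\yy^\ax\theta_J. $$
Every other choice replaces indices in $W_c$ by $k$ or $l$, or an index in $U$ by $k$. Each replacement increases the height, so these terms are lower. Thus \eqref{eq: half} equals $\pm\psi_d(k)\psi_c(l)\,\yy^\ax\theta_J+\low$ for all distinct $k,l\in X\cup U$, with a fixed sign. Subtracting the same expression with $k$ and $l$ exchanged finishes the proof.
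\end{proof}

\begin{example}
Take $\ax=101$, $J=\varnothing$, $c=3$ and $d=1$. Then $L_c=\{0\}$, $M=\{2\}$, $C=\varnothing$, $U=\{3\}$ and $T_d=\{1\}$. The construction gives
$$ \Phi=yy'(x-x')(x+x'-x_1-x_2). $$
We find $\Phi(\zz_1,\zz_3)=(x_1-x_3)(x_3-x_2)y_1y_3$ and $\Phi(\zz_1,\zz_2)=0$. The value $\Phi(\zz_2,\zz_3)$ is a multiple of $y_2y_3$, and $011\prec101$.
\end{example}

\subsection{Proof of Basis}

The following argument is the syzygy form of Buchberger's criterion. It is modeled on the first steps of Haiman's Koszul resolution of $DR_n$ \cite{Haiman}, with $\Mh$ in the role of the first polygraph ring.

\begin{prop}\label{prop: lower bound}
For all $\ax\in\N^n$ and $J\subset V$, we have $\lc_{\yy^\ax\theta_J}(\Ih)\subset\af(G^-(\ax,J))$.
\end{prop}

\begin{proof}
Let $0\neq h\in\Ih$. Constant vectors lie in $\Mh$ and are killed by $\partial$, so $h=\partial v$ for some $v\in\Mh$ with $v(0)=0$. Choose such a $v$ whose leading monomial $\yy^\ax\theta_J$ is least, and let $u$ be its leading vector. Then $u(0)=0$, and $u\in\MM(G^-(\ax,J))$ by Lemma \ref{lem: leading vector}. It suffices to show that $\partial u\neq0$. For then $h$ has leading monomial $\yy^\ax\theta_J$ and leading coefficient $\partial u\in\af(G^-(\ax,J))$.

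For each pair $c,d$ in Proposition \ref{prop: lift}, define
$$ v_{cd}(k):=\sum_{l=1}^n\big(\Phi(\zz_k,\zz_l)-\Phi(\zz_k,\zz_0)\big)\qquad(k\in V). $$
Then $v_{cd}\in\Mh$, and $\partial v_{cd}=0$ because $\Phi$ is antisymmetric. By \eqref{eq: lift},
$$ v_{cd}=\big((\partial\psi_c)\psi_d-(\partial\psi_d)\psi_c\big)\,\yy^\ax\theta_J+\low. $$
The entry $v_{cd}(0)$ consists of lower terms. Subtracting it from every entry, we may also assume that $v_{cd}(0)=0$.

Suppose $\partial u=0$. By Proposition \ref{prop: graph basis}(b), subtracting a $\kk[\xx]$-combination of the $v_{cd}$ from $v$ removes its leading term. This changes neither $\partial v$ nor $v(0)$, and so contradicts the choice of $v$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By \eqref{eq: double}, \eqref{eq: dim lc} and Propositions \ref{prop: lower bound} and \ref{prop: count},
$$ 2\dim SDR_n=\dim\Sh/\Ih\ \geq\sum_{\ax\in\DD_n}\sum_{J\subset V}\dim R(G^-(\ax,J))=2\,|\BB_n|. $$
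Since $\BB_n$ spans by Corollary \ref{cor: span}, it is a basis.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Proposition \ref{prop: relations}, the subquotient indexed by $\yy^\ax\theta_J$ is a quotient of $R(G^+(\ax,J))$. The dimensions of these rings add up to $|\BB_n|=\dim SDR_n$, so none of the quotients is proper. The remaining statements follow from Proposition \ref{prop: graph basis}(a) and Lemma \ref{lem: orders}(c).
\end{proof}

\section{Hilbert Series of $SDR_n$}\label{sec:hilb}

Corollary D follows by reading off the degrees of the monomials in Theorem A. The other corollary describes the part of $\xx$-degree zero.

\begin{proof}[Proof of Corollary C]
The part of $SDR_n$ of $\xx$-degree zero is $SR_n$. By Theorem A, it has a basis of monomials $\yy^\ax\theta_J$ with all $w_c$ positive. By \eqref{eq: descent word} and \eqref{eq: schedule}, the numbers $w_c$ with $c\notin J$ are all positive exactly when the unmarked letters form a descent word. In that case consecutive unmarked heights, including $p_0$, differ by less than $N$. So a marked index $c$ has $w_c>0$ exactly when some unmarked index has greater height. This holds for all marked $c$ exactly when the index of greatest height is unmarked, and that index is the position of the leftmost largest letter.
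\end{proof}

\subsection{Connection to the Delta Conjecture}

The schedule formula of Haglund--Sergel \cite{HS} says that the right side of Corollary D equals $\sum_Pq^{\dinv(P)}t^{\area(P)}z^{k(P)}$. Here $P$ runs over parking functions of size $n$ with $k(P)$ marked contractible valleys, and the statistics are those of the valley version of the Delta conjecture \cite{HRW}. That conjecture was proved in a recent preprint of Bai--Gu--Lin--Qiu--Zhang \cite{BGLQZ}. Combining Corollary D with the coefficient of $x_1\cdots x_n$ in their theorem gives
$$ \Hilb(SDR_n;q,t,z)=\sum_{k=0}^{n-1}z^k\,\big\langle\Delta'_{e_{n-k-1}}e_n,\ h_1^n\big\rangle, $$
as predicted by Zabrocki. This is the only place where we use \cite{BGLQZ}. We do not determine the $\sym_n$-character of $SDR_n$.

\subsection{Connections to Known Bases}

The monomials of $\BB_n$ with $J=\varnothing$ are those of Carlsson--Oblomkov \cite{CO}, and they are counted by parking functions. So Section \ref{sec:des} includes an elementary proof that $\dim DR_n=(n+1)^{n-1}$, in characteristic zero and in every characteristic $p>n$.

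By Theorem B and Proposition \ref{prop: graph basis}, we may choose any rooted elimination order of each graph $G^+(\ax,J)$ and replace $w_c$ by $|E(c)|$. Every such choice gives a monomial basis of $SDR_n$. For $\ax=0\cdots0$, list the unmarked indices in increasing numerical order and then the marked ones. We get $|E(c)|=\#\{d\in[c]:d\notin J\}$, and the part of $\yy$-degree zero becomes the Sagan--Swanson basis of $SR_n$ \cite{SS,ACKMR}. Thus that basis and the descent basis of Corollary C are the two specializations $\yy=0$ and $\xx=0$ of a single basis of $SDR_n$.

\end{document}
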